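\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Zero sets in pseudoconvex domains of finite type]{Zero Sets of Nevanlinna and $H^p$ Functions in Pseudoconvex Domains of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the theorems of Henkin--Skoda and of Varopoulos in every smoothly bounded pseudoconvex domain whose Bergman kernel and metric satisfy size estimates of Catlin's kind. No convexity and no support function is needed. We also show that finite type alone is not enough for the second theorem: in $\C^5$, a connected component of a hyperplane section can fail to be the zero set of any $H^p$ function.
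\end{abstract}

\maketitle

\section{Introduction}

Two theorems govern the construction of holomorphic functions with prescribed zeros in a strictly pseudoconvex domain. G.~M.~Henkin (\cite{Hen75}) and H.~Skoda (\cite{Sko76}) showed that the Blaschke condition characterizes the zero sets of the Nevanlinna class. N.~Th.~Varopoulos (\cite{Var80}, see also \cite{AC90}) showed that a Carleson condition gives a defining function in some Hardy space.

These theorems have been carried over to weakly pseudoconvex domains one class at a time. The first was proved for domains of finite type in $\C^2$ (\cite{CNS92}), then for convex (\cite{BCD98,Cum01,DM01}) and lineally convex (\cite{CDM14}) domains of finite type. The second was proved for convex domains of finite type by W.~Alexandre (\cite{Ale17}) and for lineally convex ones by P.~Charpentier and Y.~Dupain (\cite{CD18}). For $n\geq3$ these proofs use integral kernels built from holomorphic support functions, which a pseudoconvex domain need not have. It is pointed out in \cite{CD18} that only the first half of the method extends to the geometrically separated domains of \cite{CD14}.

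In this paper we derive both theorems from the size of the Bergman kernel and metric on the diagonal. This covers all the classes above. It also covers the domains of finite type whose Levi form has corank one, has comparable eigenvalues or is locally diagonalizable, and more generally all completely geometrically separated domains.

In the opposite direction, Y.-H.~Du (\cite{Du26}) recently showed that sup-norm estimates for $\db$ can fail in finite type. We show that the theory of zero sets of $H^p$ functions breaks down too, already for a piece of a hyperplane.

\section{Main results}

Throughout, $\Omega\subset\C^n$ is a bounded pseudoconvex domain with $\mathcal C^\infty$ boundary, $\delta$ is the distance to $\partial\Omega$ and $\B$ is the unit ball. We fix $t_0>0$ so small that the inner normal $\nu=\nabla\delta$ is smooth on $\overline\Omega\cap\{\delta<3t_0\}$. A holomorphic function $f$ is in the Nevanlinna class (resp.\ in $H^p(\Omega)$) if the integrals of $\log^+|f|$ (resp.\ $|f|^p$) over the hypersurfaces $\{\delta=\eta\}$, $0<\eta<t_0$, are bounded.

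Let $K(z)$ be the Bergman kernel on the diagonal and $\omega=i\ddb\log K$ the Bergman metric. We write $|v|_z$, $d_\omega$ and $B(a,r)$ for the corresponding lengths, distance and balls.

\begin{defn}
$\Omega$ is \emph{Bergman regular} if, for some choice of $t_0$, the following estimates hold with uniform constants.
\begin{itemize}
\item[(R1)] For each $a\in\Omega$ there is an injective holomorphic map $\Phi_a:\B\to\Omega$ with $\Phi_a(0)=a$, $|\Phi_a'(0)v|_a\simeq|v|$, and $|\det\Phi_a'|^{-2}\simeq K(a)$ on $\B$.
\item[(R2)] $|d\delta_z(v)|\lesssim\delta(z)|v|_z\lesssim|v|$ for $\delta(z)<t_0$.
\item[(R3)] There is $\gamma\in(0,1]$ such that, for $\delta(z)<t_0$ and $0\le t\le t_0$,
\[
|v|_{z+t\nu(z)}\lesssim\Big(\frac{\delta(z)}{\delta(z)+t}\Big)^{\gamma}|v|_z .
\]
\end{itemize}
\end{defn}

We call the maps $\Phi_a$ \emph{charts}. Condition (R1) is close to the bounded intrinsic geometry of A.~Zimmer (\cite{Zim21}), and (R3) plays the role of finite type.

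\begin{prop}\label{prop:examples}
A domain of finite type is Bergman regular, with polynomial charts of bounded degree, in each of the following cases:
\begin{enumerate}
\item $n=2$, or the Levi form has corank at most one;
\item the domain is decoupled, convex or lineally convex;
\item the domain is completely geometrically separated at every boundary point, in the sense of \cite{CD14}. This includes locally diagonalizable Levi forms and Levi forms with comparable eigenvalues.
\end{enumerate}
\end{prop}

For $\delta(z)\le t\le t_0$, let $z_t=z+(t-\delta(z))\nu(z)$ be the point of depth $t$ on the normal through $z$. Let $N(z)$ be the segment formed by these points, with $N(z)=\{z\}$ if $\delta(z)>t_0$. The \emph{tent} of $a\in\Omega$ is
\[
T(a)=\{z\in\Omega:\ N(z)\cap B(a,1)\neq\emptyset\}.
\]
To a positive $(1,1)$-current $\vartheta$ we attach the measure $\mu_\vartheta=\delta^{-1}\sum\omega^{j\bar k}\vartheta_{j\bar k}$, that is, its Bergman trace divided by $\delta$. Functions are identified with measures by means of the Lebesgue measure $dV$.

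\begin{defn}\label{def:carleson}
A finite positive measure $\mu$ on $\Omega$ is a \emph{Carleson measure} if
\[
\mu(T(a))\lesssim\frac1{K(a)\delta(a)},\qquad a\in\Omega .
\]
We say that $\vartheta$ is a \emph{Carleson current} if $\mu_\vartheta$ is a Carleson measure.
\end{defn}

\begin{rem}
In a lineally convex domain of finite type, with the notation of \cite{CD18}, one has $k(z,v)\simeq\delta(z)|v|_z$. Moreover $T(a)$ lies in a polydisk of size $C\delta(a)$ whose trace on $\partial\Omega$ has measure $\simeq1/(K(a)\delta(a))$. Testing on an $\omega$-orthonormal frame shows that the positive Carleson currents of \cite{CD18} satisfy Definition \ref{def:carleson}.
\end{rem}

\begin{mainthm}
Let $\Omega$ be Bergman regular, and let $X$ be a divisor in $\Omega$ whose class in $H^2(\Omega,\mathbb Z)$ vanishes. Denote its area measure by $A_X$ and its current of integration by $\vartheta_X$.
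\begin{enumerate}
\item $X$ is the zero divisor of a function of the Nevanlinna class if and only if $\int\delta\,dA_X<\infty$.
\item If $\vartheta_X$ is a Carleson current, then $X$ is the zero divisor of a function of $H^p(\Omega)$ for some $p>0$.
\end{enumerate}
\end{mainthm}

As in the ball, the condition in (2) is only sufficient: we do not characterize the zero sets of $H^p$ functions.

In the domains of Proposition \ref{prop:examples}, every hyperplane section gives a Carleson current (Proposition \ref{prop:hyperplane}). Each of its components is therefore the zero set of an $H^p$ function. This is false in general.

\begin{thm}\label{thm:example}
For $n\geq5$ there are a bounded contractible pseudoconvex domain $\Omega\subset\C^n$ of finite type with smooth real algebraic boundary, a complex hyperplane $Y$, and a connected component $X$ of $Y\cap\Omega$ with the following property. No holomorphic function satisfying $|f|\lesssim\delta^{-k}$ for some $k$ has zero set $X$, whatever the multiplicity. In particular, $X$ is not the zero set of a function of $H^p(\Omega)$ for any $p>0$.
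\end{thm}

Thus no condition which holds for hyperplanes and passes to subdivisors can give a Varopoulos theorem in all domains of finite type. We do not claim that this $X$ satisfies Definition \ref{def:carleson}, which is designed for regular domains.

The Main Theorem rests on a pointwise estimate for the Poincar\'e--Lelong equation. A \emph{weight} is a function $M>0$ such that $\log M$ is Lipschitz for $d_\omega$. We put
\[
IM(z)=\int_{\delta(z)}^{t_0}M(z_t)\,\frac{dt}t\quad\text{if }\delta(z)<t_0,\qquad IM(z)=0\quad\text{otherwise}.
\]
We say that $M$ \emph{dominates} $\vartheta$ if $K(a)\delta(a)\mu_\vartheta(B(a,1))\lesssim M(a)$ for all $a$. In the next two statements $\Omega$ is Bergman regular, $u\not\equiv-\infty$ is plurisubharmonic and $\vartheta=i\ddb u$.

\begin{thm}\label{thm:weights}
\begin{enumerate}
\item If $\int\delta\,\Delta u<\infty$, then $\vartheta$ is dominated by a weight $M$ with $\sup_\eta\int_{\delta=\eta}IM\,d\sigma<\infty$.
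\item If $\vartheta$ is a Carleson current, it is dominated by a weight $M$ with $\sup_\eta\int_{\delta=\eta}e^{pIM}d\sigma<\infty$ for some $p>0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:potential}
If a weight $M$ dominates $\vartheta$, there are a holomorphic function $G$ on $\Omega$ and a constant $C$ such that $u-\re G\le C(1+IM)$.
\end{thm}

To deduce the Main Theorem, take by Oka's theorem a holomorphic function $f_0$ with divisor $X$. Apply both statements to $u=\log|f_0|$ and set $f=f_0e^{-G}$. The necessity in (1) is the classical consequence of Green's formula.

The usual route is to solve $d$ and then $\db_b$ with sharp estimates. We use instead H\"ormander's theorem with the weight $\delta^{2N}$, which gives sharp pointwise estimates when $N$ is large. We apply it to the $N$-th derivative of a regularization of $u$ in a transverse direction, and integrate $N$ times. This can only be done locally. However, the error made in patching is smaller than the datum by a factor $\delta^\gamma$, so the construction can be repeated.

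Section \ref{sec:geometry} contains the geometry and the proof of Proposition \ref{prop:examples}. Theorems \ref{thm:weights}, \ref{thm:potential} and \ref{thm:example} are proved in Sections \ref{sec:currents}, \ref{sec:potential} and \ref{sec:example}.

\section{Geometry of Bergman regular domains}\label{sec:geometry}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
We use the known estimates of the Bergman kernel and metric: \cite{Cat89,Cho94,Cho95} in case (1), \cite{McN91,NPZ11,CD14} in case (2), and \cite{CD14} in case (3). Near any boundary point they give two facts.

First, each $a\in\Omega$ is the center of a polydisk contained in $\Omega$, in polynomial coordinates of bounded degree with Jacobian of modulus $\simeq1$. The value $K(a)$ is comparable to the inverse of the volume of this polydisk, and $|\cdot|_a$ is comparable to the norm that it defines. Rescaling the polydisk gives (R1).

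Second,
\[
|v|_z\simeq\sum_j\Big|\frac{Q_j(z,v)}{\delta(z)}\Big|^{1/k_j}.
\]
The sum is finite, $Q_j$ is a homogeneous polynomial of degree $k_j$ in $(v,\bar v)$ with coefficients smooth up to the boundary, and $\sum|Q_j|^{1/k_j}\gtrsim|v|$. Here $Q_1=\partial\rho(v)$ for a defining function $\rho$, and the other $Q_j$ are derivatives of $\rho$ or of its Levi form.

This gives (R2), and $|v|\lesssim\delta(z)^\gamma|v|_z$ with $\gamma=1/\max k_j$. Since $|Q_j(z+t\nu,v)|\le|Q_j(z,v)|+Ct|v|^{k_j}$, we also get
\[
|v|_{z+t\nu}\lesssim\Big(\frac{\delta}{\delta+t}\Big)^\gamma|v|_z+|v|,
\]
and (R3) follows.
\end{proof}

Until the end of Section \ref{sec:potential}, $\Omega$ is Bergman regular. By (R2), and by (R3) with $t=t_0$,
\begin{equation}\label{eq:euclid}
\delta(z)^{-\gamma}|v|\lesssim|v|_z\lesssim\delta(z)^{-1}|v|,\qquad z\in\Omega .
\end{equation}

\begin{lem}
$K$ and $\delta$ are weights. After replacing $\Phi_a(\zeta)$ by $\Phi_a(c\zeta)$ for a small fixed $c$, the metric $\Phi_a^*\omega$ is uniformly comparable to the Euclidean one on $\overline\B$, and $P_a:=\Phi_a(\overline\B)\subset B(a,1)$.
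\end{lem}

\begin{proof}
For $\delta$ this follows from (R2). Put $J=\det\Phi_a'$ and
\[
k(\zeta,\zeta')=K(\Phi_a(\zeta),\Phi_a(\zeta'))J(\zeta)\overline{J(\zeta')}.
\]
On the diagonal, $k$ is at most the Bergman kernel of $\B$. By the Cauchy--Schwarz inequality and Cauchy's estimates, the derivatives of $k$ are uniformly bounded on $\frac12\B\times\frac12\B$. As $k(0,0)\simeq1$, the function $\log k(\zeta,\zeta)$ has bounded $\mathcal C^3$ norm on a fixed ball. Its complex Hessian is $\Phi_a^*\omega$. This is comparable to the identity at $0$, hence on a fixed smaller ball. Finally $\log|J|$ is harmonic with bounded oscillation, so $\log K\circ\Phi_a$ has bounded gradient at $0$.
\end{proof}

Thus $K\,dV$ is comparable to the Lebesgue measure in every chart. Also, for $s<s'\le1$, a curve starting in $\Phi_a(s\B)$ with Bergman length at most $c(s'-s)$ stays in $\Phi_a(s'\B)$.

Fix $r_0$ with $B(a,4r_0)\subset\Phi_a(\frac18\B)$ for all $a$, and a maximal $r_0$-separated sequence $(a_i)$. Each ball $B(a_i,4r_0)$ contains a bounded number of points of this sequence. Cutting curves into pieces of length at most $r_0$, we see that a ball of radius $R$ contains at most $Ce^{CR}$ of them. So the $P_{a_i}$ have bounded overlap. Moreover, for any weight $M$,
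\begin{equation}\label{eq:kernel}
\int_\Omega e^{-Ad_\omega(a,\cdot)}MK\,dV\lesssim M(a)
\end{equation}
as soon as $A$ is large in terms of the Lipschitz constant of $\log M$.

Near a boundary point, choose unitary coordinates $(z',w)$, $w=x+iy$, centered at that point, in which $e=\partial/\partial x$ is the inner normal. Consider the boxes
\[
W=\{|z'|<r,\ |y|<r,\ |x|<2r\},\qquad U=\{|z'|,|y|,|x|<r/2\}.
\]
For $r$ small, $W\cap\Omega=W\cap\{x>q(z',y)\}$ with $|q|<r/4$, and on this set $|\nu-e|\le1/10$ and $\delta+r<t_0$. Note that $\overline U+re$ is a compact subset of $W\cap\Omega$. We fix finitely many such boxes $U$ covering $\partial\Omega$, and nonnegative functions $\chi_U\in\mathcal C_0^\infty(U)$ whose sum is $1$ near $\partial\Omega$.

\begin{lem}\label{lem:translation}
For $z\in W\cap\Omega$ and $0\le t\le r$ we have $\delta(z+te)\simeq\delta(z)+t$ and
\[
d_\omega(z+te,z+t\nu(z))\lesssim1,\qquad d_\omega(z,z+te)\lesssim\log\Big(1+\frac t{\delta(z)}\Big),
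\]
\[
|v|_{z+te}\lesssim\Big(\frac{\delta(z)}{\delta(z)+t}\Big)^\gamma|v|_z .
\]
\end{lem}

\begin{proof}
The segment from $z+t\nu(z)$ to $z+te$ has length at most $t/10$, so $\delta\simeq\delta(z)+t$ on it. With \eqref{eq:euclid} this gives the first three assertions.

By (R3), the last one follows if $|v|_b\lesssim|v|_a$ whenever $|b-a|\le c\delta(a)$. For small $c$, \eqref{eq:euclid} shows that $\zeta\mapsto\Phi_a^{-1}(\Phi_a(\zeta)+b-a)$ maps $\frac12\B$ holomorphically into $\B$. Its derivative at $0$ is therefore bounded, which is the required inequality.
\end{proof}

For a smooth form $\alpha$ and a function $M>0$, we write $\alpha=O(M)$ on a set $E$ if, for every $k$, the derivatives of order at most $k$ of $\Phi_a^*\alpha$ at $0$ are bounded by $C_kM(a)$ for all $a\in E$. This notation is compatible with products, $\partial$ and $\db$. We denote by $D^\beta$ the derivatives in the real coordinates of $\C^n$, acting on the coefficients of forms.

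\begin{lem}\label{lem:calculus}
Let $\alpha=O(M)$ on $\Omega$.
\begin{enumerate}
\item $D^\beta\alpha=O(M\delta^{-|\beta|})$, and the contraction of $\alpha$ with a constant vector field is $O(M/\delta)$.
\item $\alpha(\cdot+te)=O(M(\cdot+te))$ on $U\cap\Omega$, uniformly for $0\le t\le r$.
\item If $\chi\in\mathcal C^\infty(\C^n)$, then $\chi=O(1)$ and $d\chi=O(\delta^\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
All three follow from Cauchy's estimates. In the chart $\Phi_a$, the fields $\partial/\partial z_j$ are holomorphic and of size $\lesssim1/\delta(a)$. This gives (1), since $D^\beta$ is an iterated Lie derivative. By Lemma \ref{lem:translation}, $\zeta\mapsto\Phi_{a+te}^{-1}(\Phi_a(\zeta)+te)$ maps a fixed ball holomorphically into $\B$, which gives (2). Finally $|\Phi_a'|\lesssim\delta(a)^\gamma$ by \eqref{eq:euclid}, which gives (3).
\end{proof}

The transition maps between charts have bounded derivatives for the same reason. Hence there is a partition of unity $(\psi_i)$ with $\psi_i$ supported in $\Phi_{a_i}(\frac14\B)$ and $\psi_i=O(1)$ uniformly. The smooth functions $\varrho_a=\sum_id_\omega(a,a_i)\psi_i$ satisfy, uniformly in $a$,
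\begin{equation}\label{eq:smoothdist}
|\varrho_a-d_\omega(a,\cdot)|\lesssim1,\qquad d\varrho_a=O(1).
\end{equation}

\section{Some properties of Blaschke and Carleson currents}\label{sec:currents}

In this section $\vartheta=i\ddb u\geq0$ and $\mu=\mu_\vartheta$. The first proposition extends the anisotropic Malliavin estimate of \cite{BCD98}.

\begin{prop}\label{prop:malliavin}
If $\int\delta\,\Delta u<\infty$, then $\mu(\Omega)<\infty$.
\end{prop}

\begin{proof}
Let $L$ be large; the constants $C$ below do not depend on it. Take $\varepsilon_0=\varepsilon_0(L)$ so small that $2L\varepsilon_0\le r$ and that each $a$ with $\varepsilon:=\delta(a)<\varepsilon_0$ has $P_a\subset W$ for one of the boxes. We claim that
\begin{multline}\label{eq:local}
\mu\big(\Phi_a(\tfrac12\B)\big)\le\frac{C}{L^{2\gamma}\varepsilon}\int_{L\varepsilon}^{2L\varepsilon}\mu(P_a+te)\,dt\\
+CL\int_0^{2L\varepsilon}(\Delta u)(P_a+te)\,dt .
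\end{multline}
The set on the left is open and those on the right are compact, so by convolution we may assume that $u$ is smooth.

The function $g(\zeta,s)=u(\Phi_a(\zeta)+se)$, $s\in\C$, is plurisubharmonic. Fix $\chi\in\mathcal C_0^\infty(\B)$ equal to $1$ on $\frac12\B$, and set, for real $t$,
\[
H(t)=\int_\B\chi^2\sum_kg_{k\bar k}(\zeta,t)\,dV(\zeta),\qquad E(t)=\int_\B g_{s\bar s}(\zeta,t)\,dV(\zeta).
\]
Integration by parts gives $H'=-4\re\int\chi\sum_k\chi_kg_{s\bar k}$. As $|g_{s\bar k}|^2\le g_{s\bar s}g_{k\bar k}$, we obtain $|H'|\le C\sqrt{HE}$. Hence
\[
H(0)\le2H(t)+Ct\int_0^tE(s)\,ds .
\]
Now $H(0)\gtrsim K(a)\varepsilon\,\mu(\Phi_a(\frac12\B))$ and $E(s)\lesssim K(a)(\Delta u)(P_a+se)$. For $L\varepsilon\le t\le2L\varepsilon$, Lemma \ref{lem:translation} shows that the vectors $\partial\Phi_a/\partial\zeta_k$ have length $\lesssim L^{-\gamma}$ at $\Phi_a(\zeta)+te$. So
\[
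H(t)\lesssim L^{-2\gamma}K(a)L\varepsilon\,\mu(P_a+te).
\]
Averaging over these $t$ proves \eqref{eq:local}.

Let $\Omega_\eta=\{\delta>\eta\}$. We sum \eqref{eq:local} over the $a_i$ such that $\delta(a_i)<\varepsilon_0$ and $P_{a_i}$ meets $\Omega_\eta$. For $L$ large, the translates in the first integral lie in $\Omega_\eta$.

Fix a box and a point $z$. The $t$ with $z-te\in W\cap\Omega$ form an interval, on which $\delta(z-te)$ decreases at a rate between $9/10$ and $1$. By bounded overlap,
\[
\sum_i\frac1{\delta(a_i)}\int_{L\delta(a_i)}^{2L\delta(a_i)}\mathbf 1_{P_{a_i}}(z-te)\,dt\lesssim\int_{\delta(z-te)\simeq\delta(z)/L}\frac{dt}{\delta(z-te)}\lesssim1 .
\]
Likewise $\sum_i\int_0^{2L\delta(a_i)}\mathbf 1_{P_{a_i}}(z-te)\,dt\lesssim\delta(z)$. Therefore
\[
\mu(\Omega_\eta)\le CL^{-2\gamma}\mu(\Omega_\eta)+CL\int\delta\,\Delta u+\mu(S_L),
\]
where the compact set $S_L\subset\Omega$ does not depend on $\eta$. Choose $L$ with $CL^{-2\gamma}\le1/2$ and let $\eta\to0$.
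\end{proof}

In the next lemma the constants depend on $F$ only through the Lipschitz constant of $\log F$.

\begin{lem}\label{lem:embedding}
Let $F$ be a weight.
\begin{enumerate}
\item $F+IF$ is a weight. If $F$ is bounded, $IF$ is Lipschitz for $d_\omega$ with constant $\lesssim\sup F$.
\item If $m$ is a Carleson measure, then $\int(F+IF)\,dm\lesssim\int F\,dV/\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The differential of $z\mapsto z_t$ sends $v$ to $v-d\delta(v)\nu+(t-\delta)d\nu(v)$. By (R2), (R3) and \eqref{eq:euclid}, this vector has length $\lesssim(\delta(z)/t)^\gamma|v|_z$ at $z_t$. Thus, almost everywhere,
\[
|d(IF)|_\omega(z)\lesssim F(z)+\int_{\delta(z)}^{t_0}F(z_t)\Big(\frac{\delta(z)}t\Big)^\gamma\frac{dt}t,
\]
which proves (1).

We have $F(y)\lesssim\int_{B(y,1)}FK\,dV$, and the set of $t$ with $z_t\in B(a,1)$ has bounded measure for $dt/t$. Hence
\[
(F+IF)(z)\lesssim\int\mathbf 1_{T(a)}(z)F(a)K(a)\,dV(a).
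\]
Integrating in $z$ gives (2).
\end{proof}

Conversely, the Carleson condition can be tested on weights. For a large fixed $A_0$, put $F_a=e^{-A_0d_\omega(a,\cdot)}$ and $J_a=F_a+IF_a$. Then
\begin{equation}\label{eq:test}
\int F_a\frac{dV}\delta\lesssim\frac1{K(a)\delta(a)},\qquad J_a\gtrsim1\ \text{ on }T(a).
\end{equation}
The first inequality is \eqref{eq:kernel}. For the second, let $y\in N(z)\cap B(a,1)$. If $N(z)$ has length at least $1$ for $dt/t$, then $F_a\gtrsim1$ on a piece of length $1$ through $y$. If not, then $d_\omega(z,y)\lesssim1$ and $F_a(z)\gtrsim1$.

\begin{proof}[Proof of Theorem \ref{thm:weights}]
In both cases $\mu$ is finite, and we may assume $\mu\ne0$. For $A$ large,
\[
M(z)=\int e^{-Ad_\omega(z,\zeta)}K(\zeta)\delta(\zeta)\,d\mu(\zeta)
\]
is a weight dominating $\vartheta$. Put $dm=M\,dV/\delta$. By \eqref{eq:kernel}, $m(\Omega)\lesssim\mu(\Omega)$. In normal coordinates one sees that, for any $F\geq0$,
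\begin{equation}\label{eq:level}
\int_{\delta=\eta}IF\,d\sigma\lesssim\int F\,\frac{dV}\delta .
\end{equation}
This proves (1).

Now let $\mu$ be a Carleson measure. By Lemma \ref{lem:embedding} and \eqref{eq:kernel}, $M$ is bounded. The functions $\log J_a$ are uniformly Lipschitz. So for $A$ large, \eqref{eq:test}, \eqref{eq:kernel} and Lemma \ref{lem:embedding} give
\[
m(T(a))\lesssim\int J_a\,dm\lesssim\int J_a\,d\mu\lesssim\frac1{K(a)\delta(a)} .
\]
Thus $m$ is a Carleson measure.

Fix $\eta$ and $0<p\le1$, and set
\[
M_\eta=M\min(1,\delta/\eta),\qquad E=e^{pIM_\eta},\qquad F=M_\eta E .
\]
By Lemma \ref{lem:embedding}, $\log F$ is Lipschitz uniformly in $\eta$ and $p$. Since $IM_\eta$ is bounded, $\int F\,dV/\delta$ is finite. Integration along normals gives $E=1+pIF$. Hence
\[
\int F\frac{dV}\delta\le\int E\,dm\le m(\Omega)+Cp\int F\frac{dV}\delta .
\]
If $Cp\le1/2$, the left side is at most $2m(\Omega)$. On $\{\delta=\eta\}$ we have $e^{pIM}=E=1+pIF$, and \eqref{eq:level} finishes the proof.
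\end{proof}

The last result of this section serves only for the comparison with Theorem \ref{thm:example}.

\begin{prop}\label{prop:hyperplane}
If the charts are polynomials of bounded degree, the current of integration on a complex hyperplane is a Carleson current.
\end{prop}

\begin{proof}
Let $u=\log|l|$ with $l$ affine, and write $F=F_a$, $J=J_a$. For $z\in P_{a_i}+te$ and $t\le2L\delta(a_i)$, Lemmas \ref{lem:translation} and \ref{lem:embedding} give
\[
J(a_i)\le J(a_i+t\nu(a_i))+C_LF(a_i)\le CJ(z)+C_L'F(z),
\]
with $C$ independent of $L$. Also $J\le C_LF$ on $S_L$. Multiplying \eqref{eq:local} by $J(a_i)$ before summing, we get as above
\[
\int J\,d\mu\lesssim\int F\,d\mu+\int J\delta\,\Delta u .
\]
By \eqref{eq:test} it suffices to bound both terms by $C\int F\,dV/\delta$.

The zero set of the polynomial $l\circ\Phi_{a_i}$ has bounded area in $\B$. So $\vartheta$ is dominated by a constant, which takes care of the first term. For the second, averaging $F$ over the Euclidean balls of center $z_t$ and radius $t/2$ gives
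\[
J(z)\lesssim\int_{|x-z|<3\delta(x)}F(x)\delta(x)^{-2n}\,dV(x).
\]
The mass of $\delta\,\Delta u$ on $\Omega\cap\{|z-x|<3\delta(x)\}$ is $\lesssim\delta(x)^{2n-1}$, and Fubini's theorem concludes.
\end{proof}

\section{Proof of Theorem \ref{thm:potential}}\label{sec:potential}

We begin with a plurisubharmonic function of the kind introduced in \cite{Cat89}. Here it is obtained from the Bergman kernel.

\begin{lem}\label{lem:psh}
There are $b>0$ and $\varphi\in\mathcal C^\infty(\Omega)$ such that $i\ddb\varphi\geq\omega$ and $\varphi+b\log\delta$ is bounded.
\end{lem}

\begin{proof}
By \cite{DF77} there are a smooth defining function $\rho$ and $c>0$ such that $-(-\rho)^c$ is strictly plurisubharmonic in $\Omega$. So $\ell=-\log(-\rho)$ satisfies $i\ddb\ell>c\,i\partial\ell\wedge\db\ell$.

Let $S_j=\{|\ell-j|<1\}$. For $j$ large, consider on $S_j\cap U$ the function
\[
h_{U,j}(z)=\log K(z)-\log K\big(z+L\exp(-j)\,e\big).
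\]
By Lemma \ref{lem:translation},
\[
|h_{U,j}|\le C\log L,\qquad|dh_{U,j}|_\omega\le C,\qquad i\ddb h_{U,j}\geq(1-CL^{-2\gamma})\omega .
\]
Fix $L$ with $CL^{-2\gamma}\le1/4$ and put $H_j=\sum_U\chi_Uh_{U,j}$. Since $d\chi_U=O(\delta^\gamma)$, there is $j_0$ such that $i\ddb H_j\geq\omega/2$ and $|H_j|+|dH_j|_\omega\le C$ on $S_j$ for $j\geq j_0$.

Take $\kappa\geq0$ in $\mathcal C_0^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\kappa(\cdot-j)=1$, and let $H=\sum_{j\geq j_0}\kappa(\ell-j)H_j$. Applying the Cauchy--Schwarz inequality to the cross terms, we get on $\{\ell\geq j_0\}$
\[
i\ddb H\geq\tfrac14\omega-C\,i\partial\ell\wedge\db\ell-C\,i\ddb\ell\geq\tfrac14\omega-C'\,i\ddb\ell .
\]
For a larger $C'$ the resulting inequality also holds on the compact set $\{\ell\le j_0\}$. Take $\varphi=4H+4C'\ell$.
\end{proof}

\begin{prop}\label{prop:dbar}
Let $M$ be a weight and let $N$ be large enough, depending on $M$. For each $\db$-closed $(0,1)$-form $f=O(M\delta^{-N})$ on $\Omega$, there is $v=O(M\delta^{-N})$ with $\db v=f$.
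\end{prop}

\begin{proof}
We use H\"ormander's theorem (\cite{Hor65,Dem82}) in the following form. If $D\Subset\Omega$ is pseudoconvex and $i\ddb\psi\geq k\omega$, the solution of $\db v=f$ which is orthogonal to the holomorphic functions in $L^2(D,e^{-\psi})$ satisfies $\int_D|v|^2e^{-\psi}\le\frac Ck\int_D|f|_\omega^2e^{-\psi}$. We combine it with the change of weight of \cite{BC00}.

Put $k=2N/b$ and $\psi=k\varphi$, so that $e^{-\psi}\simeq\delta^{2N}$. Let $v_j$ be the above solution on $D_j=\{\ell<j\}$. Fix $A$ such that \eqref{eq:kernel} holds for the weight $M^2/K$, and put $\phi=-A\varrho_a$.

By \eqref{eq:smoothdist}, $i\ddb(\psi+\phi)\geq k\omega/2$ for $N$ large, uniformly in $a$. The function $v_je^\phi$ is orthogonal to the holomorphic functions in $L^2(D_j,e^{-\psi-\phi})$. Hence
\[
\int_{D_j}|v_j|^2e^{\phi-\psi}\,dV\le\frac{2C}k\int_{D_j}|f+v_j\db\phi|^2_\omega e^{\phi-\psi}\,dV .
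\]
As $|\db\phi|_\omega\lesssim A$, the term containing $v_j$ on the right is absorbed for $N$ large. So, for all $a$ and $j$,
\[
\int_{D_j}|v_j|^2\delta^{2N}e^{-Ad_\omega(a,\cdot)}dV\lesssim\int_\Omega M^2e^{-Ad_\omega(a,\cdot)}dV\lesssim\frac{M(a)^2}{K(a)} .
\]
The $v_j$ do not depend on $a$. A weak limit $v$ of a subsequence solves $\db v=f$ and satisfies $\|v\circ\Phi_a\|_{L^2(\B)}\lesssim M(a)\delta(a)^{-N}$ for all $a$. Interior elliptic estimates in $\B$ give the conclusion.
\end{proof}

For a weight $M$, let $\mathcal E(M)$ be the set of real functions $u\in\mathcal C^\infty(\Omega)$ such that
\[
D^\alpha\ddb u=O(M\delta^{-|\alpha|})\quad\text{whenever $|\alpha|$ is large enough.}
\]
No positivity is required. The next proposition is the main step.

\begin{prop}\label{prop:gain}
If $u\in\mathcal E(M)$, there is a smooth real function $u'$ such that $|u'|\lesssim1+IM$ and $u-u'\in\mathcal E(\delta^\gamma M)$.
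\end{prop}

\begin{proof}
Fix a pair of boxes $U\subset W$ with coordinates $(z',w)$, and a large integer $N$. The form $\db\partial_w^Nu$ is the contraction of $\partial_w^{N-1}\ddb u$ with $\partial_w$. By Lemma \ref{lem:calculus} it is $O(M\delta^{-N})$. The same holds for the mixed derivatives $\partial_w^k\partial_{\bar w}^{N-k}u$, $0<k<N$.

Proposition \ref{prop:dbar} gives $v=O(M\delta^{-N})$ such that $\partial_w^Nu-v$ is holomorphic. The slices of $W\cap\Omega$ with $z'$ fixed are simply connected and contain the point $w=r$. Integrating $N$ times from that point, we find a holomorphic function $F$ on $W\cap\Omega$ with $\partial_w^NF=\partial_w^Nu-v$. Put $u_U=u-F-\overline F$. Then $\ddb u_U=\ddb u$, and, since $\partial_x=\partial_w+\partial_{\bar w}$,
\[
g:=\partial_x^Nu_U=v+\bar v+\sum_{0<k<N}\binom Nk\partial_w^k\partial_{\bar w}^{N-k}u=O(M\delta^{-N}).
\]
For $z\in U\cap\Omega$, Taylor's formula at $z+re$ reads
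\begin{equation}\label{eq:taylor}
u_U(z)=\sum_{k<N}\frac{(-r)^k}{k!}\partial_x^ku_U(z+re)+\frac{(-1)^N}{(N-1)!}\int_0^rt^{N-1}g(z+te)\,dt .
\end{equation}
The first sum is smooth in a neighborhood of $\overline U$. By Lemma \ref{lem:translation},
\[
|u_U(z)|\lesssim1+\int_0^r\frac{M(z+te)}{\delta(z)+t}\,dt\lesssim1+IM(z).
\]
Differentiating \eqref{eq:taylor} and using Lemma \ref{lem:calculus}, we also get on $U\cap\Omega$
\[
D^\beta u_U=O\Big(1+\int_0^r\frac{M(\cdot+te)}{(\delta+t)^{1+|\beta|}}\,dt\Big).
\]
Since $M$ is a weight, Lemma \ref{lem:translation} provides an integer $L$ with $M\gtrsim\delta^L$ and $M(z+te)\lesssim M(z)(1+t/\delta(z))^L$. Consequently
\begin{equation}\label{eq:derivatives}
D^\beta u_U=O\big(M\delta^{-\max(|\beta|,L+1)}\big)\quad\text{on }U\cap\Omega .
\end{equation}

Now let $u'=\sum_U\chi_Uu_U$. Then $|u'|\lesssim1+IM$, and near $\partial\Omega$
\[
\ddb(u'-u)=\sum_U\big(u_U\,\ddb\chi_U+\partial\chi_U\wedge\db u_U+\partial u_U\wedge\db\chi_U\big).
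\]
Apply $D^\alpha$ with $|\alpha|\geq L+1$. Each term given by Leibniz' rule contains a factor $\partial\chi$, $\db\chi$ or $\ddb\chi$ with $\chi\in\mathcal C^\infty(\C^n)$, which is $O(\delta^\gamma)$. The other factor is $O(M\delta^{-|\alpha|})$ by \eqref{eq:derivatives}. Thus $u-u'\in\mathcal E(\delta^\gamma M)$.
\end{proof}

As in \cite{CDM14}, the final remainder is treated by Kohn's theorem (\cite{Koh73}): a $\db$-closed $(0,1)$-form with coefficients in the Sobolev space $W^{k,2}(\Omega)$ is $\db$ of a function of $W^{k,2}(\Omega)$.

\begin{lem}\label{lem:kohn}
If $u\in\mathcal E(\delta^{n+5})$, there is a holomorphic function $G$ on $\Omega$ such that $u-\re G$ is bounded.
\end{lem}

\begin{proof}
By \eqref{eq:euclid}, the coefficients of $D^\alpha\ddb u$ are $\lesssim\delta^{n+3-|\alpha|}$ for $|\alpha|$ large. Repeated integration along normals shows that they are bounded for $|\alpha|\le n+2$. So $\ddb u$ is of class $\mathcal C^{n+1}$ on $\overline\Omega$.

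Let $\theta=i(\db-\partial)u$, so that $d\theta=2i\ddb u$. Let $R_t$ be the flow of a smooth vector field $Z$ on $\overline\Omega$ equal to $\nu$ near the boundary. Cartan's formula gives $\theta=\beta+d\psi$, where $\psi\in\mathcal C^\infty(\Omega)$ is real and
\[
\beta=R_1^*\theta-\int_0^1R_t^*(\iota_Zd\theta)\,dt .
\]
As $R_1(\overline\Omega)\subset\Omega$, the form $\beta$ is $\mathcal C^{n+1}$ on $\overline\Omega$. Its $(0,1)$-part is $\db$-closed, because $d\beta$ has type $(1,1)$. By Kohn's theorem and Sobolev's embedding, $\beta^{0,1}=\db v$ with $v$ bounded. Then $i\db u=\db(v+\psi)$, so $G=u+i(v+\psi)$ is holomorphic, and $u-\re G=\operatorname{Im}v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
We first regularize $u$. Recall the classical interior estimate for the Poincar\'e--Lelong equation (see \cite{Sko76}): if $g$ is plurisubharmonic in $\B$, there is a pluriharmonic function $h$ on $\frac12\B$ with
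\[
\int_{\frac12\B}|g-h|\,dV\le C\int_\B\Delta g .
\]
For $g=u\circ\Phi_{a_i}$ the right side is $\lesssim K(a_i)\delta(a_i)\mu_\vartheta(P_{a_i})\lesssim M(a_i)$. So there are pluriharmonic functions $h_i$ on $\Phi_{a_i}(\frac12\B)$ with
\[
\int_{\Phi_{a_i}(\frac12\B)}|u-h_i|K\,dV\lesssim M(a_i).
\]
By the mean value inequality, $u-h_i\le CM$ on the support of $\psi_i$. By interior estimates for harmonic functions, $h_i-h_j=O(M)$ where the supports of $\psi_i$ and $\psi_j$ meet. Put $\tilde u=\sum\psi_ih_i$. Then $u\le\tilde u+CM$, and on the support of $\psi_j$
\[
\ddb\tilde u=\ddb\sum_i\psi_i(h_i-h_j)=O(M).
\]
By Lemma \ref{lem:calculus}, $\tilde u\in\mathcal E(M)$.

Apply Proposition \ref{prop:gain} $k$ times, with the weights $M,\delta^\gamma M,\delta^{2\gamma}M,\dots$ We get $\tilde u=u'+u''$ with $|u'|\lesssim1+IM$ and $u''\in\mathcal E(\delta^{k\gamma}M)$. A weight grows at most like a power of $1/\delta$, so $\delta^{k\gamma}M\lesssim\delta^{n+5}$ for $k$ large. Lemma \ref{lem:kohn} then gives $G$ with
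\[
u-\re G\le C(1+IM+M).
\]
Finally $M\lesssim1+IM$, since $M(z_t)\simeq M(z)$ for $\delta(z)\le t\le2\delta(z)\le t_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

The idea of obstructing holomorphic corrections goes back to N.~Sibony (\cite{Sib80}). Du (\cite{Du26}) carried it out in finite type with a domain that is thin around a singular curve. We use a union of lines and apply the obstruction to $\log f$.

Let $n\geq3$. For $(z,w)\in\C^{n-1}\times\C$, put
\[
\rho(z,w)=\big|w-\tfrac12\big|^2+|z_1|^{120}+4\sum_{k=2}^{n-1}|z_k^5-z_1^5|^2-\tfrac14,\qquad\Omega=\{\rho<0\}.
\]
The function $\rho$ is plurisubharmonic and proper. It increases with positive derivative along the open rays issuing from $(0,\frac12)$. So $\Omega$ is bounded, smooth, star-shaped and pseudoconvex. Its boundary is compact and real analytic, hence of finite type (\cite{DF78,DA82}).

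Let $Y=\{w=z_1^{10}\}$. The automorphism $(z,w)\mapsto(z,w-z_1^{10})$ turns $Y$ into a hyperplane and preserves the other properties in the statement. We may therefore work with $\Omega$ and $Y$.

On $Y\cap\Omega$ we have $4|z_k^5-z_1^5|^2<\re w\le|z_1|^{10}$. So $\re w>0$ and $|(z_k/z_1)^5-1|<1/2$. Let $X$ be the component of $Y\cap\Omega$ containing the points $(t,\dots,t,t^{10})$ for small $t>0$. By connectedness,
\begin{equation}\label{eq:sheet}
z_1=w^{1/10}\ \text{(principal root)}\quad\text{and}\quad|\arg(z_k/z_1)|<\pi/5\quad\text{on }X .
\end{equation}

Suppose that $f$ is holomorphic on $\Omega$, has zero set $X$, and is bounded by a power of $1/\delta$. There is $C_0$ such that, for small $\varepsilon>0$, we have $\log|f|\le C_0\log(1/\varepsilon)$ on $\{\rho\le-\varepsilon/4\}$. The function $f(0,\cdot)$ has no zeros. Hence
\[
h_\varepsilon(w)=C_0\log(1/\varepsilon)-\log|f(0,w)|
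\]
is harmonic and nonnegative on the disk $|w-\frac12|\le\frac12-\frac\varepsilon2$. By Harnack's inequality,
\begin{equation}\label{eq:upper}
\Lambda:=h_\varepsilon(\varepsilon)\le\frac2\varepsilon h_\varepsilon(\tfrac12)\lesssim\frac1\varepsilon\log\frac1\varepsilon .
\end{equation}

\begin{lem}\label{lem:lower}
With $j=4n-9$, we have $\Lambda\gtrsim\varepsilon^{-11j/120}$ as $\varepsilon\to0$.
\end{lem}

\begin{proof}
Put $s=\varepsilon^{1/10}$ and $R=(\varepsilon/2)^{1/120}$, so that $s<R/2$ for small $\varepsilon$. Let $\xi=(\xi_2,\dots,\xi_{n-1})$ run over the families of fifth roots of unity, and set
\[
f_\xi(t)=f(t,\xi_2t,\dots,\xi_{n-1}t,\varepsilon),\qquad|t|\le R .
\]
On these disks $\rho\le\varepsilon^2-\varepsilon/2\le-\varepsilon/4$. Thus $\log|f_\xi|\le\log|f_\xi(0)|+\Lambda$.

Let $c_\xi$ be the coefficient of $t^j$ in $\log f_\xi$ at $0$. Then $c_\xi=Q(1,\xi)$, where $Q$ is the homogeneous part of degree $j$ of $\log f(\cdot,\varepsilon)$ at $z=0$. We have the Euler--Jacobi relation
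\begin{equation}\label{eq:jacobi}
\sum_\xi\xi_2\cdots\xi_{n-1}\,c_\xi=0 .
\end{equation}
Indeed, a monomial $z^\alpha$ contributes to this sum only if $\alpha_k\equiv4$ modulo $5$ for $2\le k\le n-1$. This forces $|\alpha|\geq4(n-2)>j$.

If $\xi\ne\mathbf 1=(1,\dots,1)$, then $f_\xi$ has no zeros, by \eqref{eq:sheet}. Carath\'eodory's inequality gives $|c_\xi|\le2\Lambda R^{-j}$. By \eqref{eq:jacobi}, $|c_{\mathbf 1}|\lesssim\Lambda R^{-j}$.

The function $f_{\mathbf 1}$ vanishes only at $s$, to some order $q\geq1$. Write
\[
f_{\mathbf 1}(t)=\Big(\frac{R(s-t)}{R^2-st}\Big)^qg(t).
\]
Then $g$ has no zeros, $|g|=|f_{\mathbf 1}|$ on $|t|=R$, and $|g(0)|\geq|f_{\mathbf 1}(0)|$. Carath\'eodory's inequality for $\log g$ gives
\[
\Big|c_{\mathbf 1}+\frac qj\Big(\frac1{s^j}-\frac{s^j}{R^{2j}}\Big)\Big|\le2\Lambda R^{-j}.
\]
Hence $\Lambda\gtrsim(R/s)^j\simeq\varepsilon^{-11j/120}$.
\end{proof}

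For $n\geq5$ we have $j\geq11$, so $11j/120>1$. The lemma then contradicts \eqref{eq:upper}, and Theorem \ref{thm:example} is proved.

\begin{rem}
For $n=3$ and $n=4$, Lemma \ref{lem:lower} still forces every function of polynomial growth with zero set $X$ to satisfy $|f(0,\varepsilon)|\le\exp(-c\varepsilon^{-11/40})$, although the disk $\{z=0\}$ does not meet $X$. We do not know whether Theorem \ref{thm:example} holds in these two dimensions. For $n=2$ it does not, by the Main Theorem and Proposition \ref{prop:hyperplane}.
\end{rem}

\end{document}
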